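\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cc}{\mathbf c}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\title[]{Stable and universal self-similar blowup for the fully parabolic Keller--Segel system in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fully parabolic Keller--Segel system in three dimensions. For every sufficiently large relaxation time $\tau$ we construct a backward self-similar solution and prove that it is stable, with no symmetry assumption, on $\R^3$ and in every smooth bounded domain. In a bounded domain its basin of attraction is open in $L^\infty\times W^{1,\infty}$ and dense in the supercritical Lebesgue--Sobolev topologies. The profile also attracts data that are far from it. On the torus, a density of arbitrary shape with mass of order $\tau^{1/3}$ and a generic signal lead, for large $\tau$, to single-point blowup with this radial profile. The proof uses no spectral theory. It combines a uniform Lipschitz estimate for the chemical potential, a matrix ODE for the shape of the collapsing core, and a Liouville theorem.
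\end{abstract}
\maketitle

\section{Introduction}

\noindent This paper concerns the Keller--Segel model of chemotaxis \cite{KS},
\begin{equation}\label{KS}
\begin{cases}
\partial_t u=\Delta u-\nabla\cdot(u\nabla v),\\
\tau\partial_t v=\Delta v-\gamma v+u,
\end{cases}
\end{equation}
for a cell density $u\ge0$ and a chemical signal $v$. Here $\tau>0$ and $\gamma\in[0,1]$. The domain $\Omega$ is $\R^3$, the torus $\TT^3=\R^3/(2\pi\mathbb Z)^3$, or a smooth bounded domain in $\R^3$ with homogeneous Neumann conditions. The problem is locally well-posed in the space $\mc X$ of data $(u_0,v_0)$ with $u_0\geq 0$ and $(u_0,\nabla v_0)\in L^\infty(\Omega)$, which we equip with the $L^\infty$-topology of $(u_0,\nabla v_0)$. Solutions are smooth for $t>0$ and continue as long as $(u,\nabla v)$ is bounded.

Most of what is known about three-dimensional singularities concerns the parabolic-elliptic simplification $\tau=\gamma=0$. For it, Brenner et al.~\cite{BCKSV} found an explicit self-similar solution and proposed it as a stable mode of collapse. Glogi\'c and Sch\"orkhuber \cite{GS} proved its radial stability, and Li and Zhou \cite{LZ} removed the symmetry assumption. For $\tau>0$ no explicit profile is available, and even radial solutions do not reduce to a scalar equation. Winkler \cite{W13} proved that many radial solutions blow up, but his argument is by contradiction and identifies neither a rate nor a profile.

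This leaves two questions. Does the original system \eqref{KS} have a stable self-similar singularity? If it does, is this singularity reached from general data, which have no symmetry and are not close to the profile? We give positive answers when $\tau$ is large.

\subsection{The main results}
For $\Omega=\R^3$ and $\gamma=0$, self-similar solutions have the form
\begin{equation}\label{SS}
u=\frac{U_\tau(y)}{T-t},\qquad v=V_\tau(y)-c_\tau\log(T-t),\qquad y=\frac{x-x_*}{\sqrt{T-t}}.
\end{equation}
We call $\cc=(T,x_*)$ the \emph{center}. The distance from a solution on $\Omega$ to \eqref{SS} is measured by
\[
d(t;\cc):=\|(T-t)u(t)-U_\tau(y)\|_{L^\infty(\Omega)}+\|\sqrt{T-t}\,\nabla v(t)-(\nabla V_\tau)(y)\|_{L^\infty(\Omega)} .
\]
The \emph{basin} $\mc B_\tau(\Omega)\subset\mc X$ is the set of data for which there is $\cc\in(0,\infty)\times\Omega$ such that the solution exists on $[0,T)$ and $d(t;\cc)\to0$ as $t\to T^-$. Throughout, $a:=(256/\pi)^{1/3}$.

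\begin{theorem}\label{Main}
There is $\tau_*$ such that the following holds for every $\tau\geq\tau_*$.
\begin{enumerate}[\rm(i)]
\item There is a solution \eqref{SS} with smooth radial $U_\tau>0$ and $V_\tau$, such that $|y||\nabla V_\tau|$ is bounded and $|y|^2U_\tau(y)\to L_\tau\in(0,\infty)$ as $|y|\to\infty$. As $\tau\to\infty$,
\[
\tau^{-1}U_\tau(\tau^{-1/3}z)\to\frac{a}{a+|z|^2}\ \text{ uniformly},\qquad L_\tau\sim a\tau^{1/3},\qquad c_\tau-1\sim\Big(\frac{\pi}{4\tau}\Big)^{1/3}.
\]
\item For all $\Omega$ and $\gamma$ as above, $\mc B_\tau(\Omega)$ is open in $\mc X$. In particular, \eqref{SS} is stable under all small perturbations in $\mc X$.
\item Let $\Omega\ne\R^3$, $1\le p<\frac32$ and $1\le q<3$. Every $(u_0,v_0)\in\mc X$ with $u_0\not\equiv0$ is a limit in $L^p\times W^{1,q}$ of elements of $\mc B_\tau(\Omega)$ with the same mass $\int u_0$.
\item Every solution with data in $\mc B_\tau(\Omega)$ satisfies
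\[
u(t,x)\le C+\frac{C}{T-t+|x-x_*|^2},\qquad \lim_{x\to x_*}|x-x_*|^2\lim_{t\to T^-}u(t,x)=L_\tau .
\]
\end{enumerate}
\end{theorem}

The second result makes no assumption of closeness to the profile.

\begin{theorem}\label{Univ}
Let $f,g\in C^\infty(\TT^3)$ with $f\geq0$ and $f\not\equiv0$. Assume that $g$ attains its maximum at a single point $x_0$ and that $\nabla^2g(x_0)$ is invertible. Then $(\tau^{1/3}f,g)\in\mc B_\tau(\TT^3)$ for all $\tau\ge\tau_0(f,g)$. As $\tau\to\infty$, the center satisfies $x_*\to x_0$ and
\begin{equation}\label{T0}
\tau^{-2/3}T\to T_0:=\frac1{\int f}\int_{\TT^3}\log\frac1{1-e^{g(x)-g(x_0)}}\,dx .
\end{equation}
\end{theorem}

\begin{remark}
The condition on $g$ is open and dense, and $f$ is arbitrary. Since $\nabla^2g(x_0)$ can be any negative definite matrix, the collapse may begin with an ellipsoidal core of arbitrary eccentricity. The theorem says that the core becomes round and forgets the data. Even the constant in the final density $L_\tau|x-x_*|^{-2}$ is universal.
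\end{remark}

\begin{remark}
The threshold $\tau_*$ is absolute but not explicit, and the threshold in Theorem \ref{Univ} depends on the data. We do not treat moderate values such as $\tau=1$.
\end{remark}

\subsection{Related results}
For $\tau=0$, further stability results for self-similar solutions are in \cite{CZ,LSZ}. The self-similar behavior and the final profile of radially decreasing solutions are studied in \cite{GMS,SW,CS}. Other mechanisms include collapsing rings \cite{CGMN} and the nonradial type I blowup of \cite{CNNZ}.

For $\tau>0$, precise blowup descriptions are known in two dimensions \cite{HV,Sch}, where the mechanism is the concentration of a steady state. In higher dimensions there are blowup criteria \cite{W13,W20a,LinZ}, and there are upper bounds for radial solutions, such as $u\lesssim|x|^{-6-\eta}$ in a three-dimensional ball \cite{W20b}. Theorem \ref{Main}(iii) is a counterpart of the radial density theorem of \cite{W13}. It holds without symmetry and identifies the singularity. Global solutions for large $\tau$ are studied in \cite{BBB}. We know of no earlier result on stable self-similar blowup for \eqref{KS} with $\tau>0$.

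Large $\tau$ means that the signal diffuses slowly. The limiting models with a non-diffusing signal are studied in \cite{RZ,OS,KSV}. The approximation $u\propto e^v$, which describes the first stage of the evolution in Theorem \ref{Univ}, appears in \cite{Wo,KSV}.

\subsection{Outline of the proofs}
Put $\e=\tau^{-1/3}$. After rescaling $t$ and $u$, the system reads
\[
\e^2\partial_tu=\Delta u-\nabla\cdot(u\nabla v),\qquad \partial_tv=\e(\Delta v-\gamma v)+u .
\]
Near the singularity we expect
\[
(T-t)u\approx(1+N^{-1}z\cdot z)^{-1},\qquad z=(x-x_*)/\sqrt{T-t},
\]
with a positive definite matrix $N$. Two effects of order $\e$ act on $N$. Diffusion of the signal widens the core. The core also draws in cells from the region $|z|\lesssim\e^{-1}$, which lowers the chemical potential $\log u-v$ and narrows the core. In the time $s=-\log(T-t)$ this gives
\[
\partial_sN\approx\e\,(4I-\beta(N)N),
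\]
where $\beta>0$ is homogeneous of degree $\frac12$. This ODE has the globally attracting equilibrium $aI$.

Sections \ref{S2} and \ref{S3} introduce the variables and a class of solutions of this shape. Section \ref{S4} proves the main linear estimate, a Lipschitz bound for the chemical potential that is uniform in $\e$. In Section \ref{S5} we justify the ODE and show that the class traps solutions until they blow up. In Section \ref{S6} we show that generic data enter the class, and that it contains only one eternal solution. By uniqueness that solution is radial and self-similar, and it attracts all trapped solutions. Section \ref{S7} deduces stability in $\mc X$ by compactness.

Several ideas come from earlier work. The core profile is that of stable blowup for $\partial_tv=\Delta v+e^v$ \cite{Br}; see also \cite{MZ}. There only the first effect is present, and it causes a logarithmic correction. Modulation by Taylor coefficients is used in \cite{HNW}, and Liouville theorems are used to prove stability of blowup in \cite{FMZ}. Section \ref{S4} uses a variant of the two-point maximum principle; see for example \cite{AC}.

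\subsection{Notation and conventions}
We write $\jb z=(1+|z|^2)^{1/2}$. The symbols $\lesssim$, $\simeq$ and $O(\cdot)$ have their usual meaning. Up to the end of Section \ref{S6} their constants are independent of $\e$. We use standard interior estimates and the Harnack inequality for the heat equation with bounded lower order coefficients \cite{Lie}.

\section{Equations in similarity variables}\label{S2}

\noindent In Sections \ref{S2}--\ref{S6}, either $\Omega=\TT^3$ and we put $\sigma=1$, or $\Omega=\R^3$, $\gamma=0$ and we put $\sigma=0$. With $\e=\tau^{-1/3}<1$ define
\[
n(t,x):=\frac{\e\,u(\e^{-2}t,x)}{1-\e^3},\quad w(t,x):=\frac{v(\e^{-2}t,x)}{1-\e^3},\quad \phi:=\log n-w,\quad\psi:=\phi+\e^3w .
\]
Until Section \ref{S7}, $t$ denotes this new time. System \eqref{KS} becomes
\begin{equation}\label{nw}
\partial_tw=\e(\Delta w-\gamma w)+n,\qquad \e^2\partial_tn=\nabla\cdot(n\nabla\psi).
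\end{equation}

\subsection{Similarity variables}
Given a center $(T,x_*)$, set
\[
r:=\sqrt{T-t},\quad s:=-\log(T-t),\quad z:=\frac{x-x_*}r,\quad \rho:=r\jb z,\quad \mc T:=\partial_s+\tfrac12z\cdot\nabla=r^2\partial_t .
\]
Derivatives are taken in $z$, except in equations written with $\partial_t$. Functions on the torus are extended periodically. Formulas and bounds involving $z$ then refer to the cell $x-x_*\in[-\pi,\pi]^3$. We write $f^\circ$ for the value of $f$ at $z=0$, and define
\begin{gather*}
W:=r^2n,\qquad Z:=e^{w^\circ-w},\qquad P:=WZ=P^\circ e^{\phi-\phi^\circ},\qquad D:=1+\tfrac12z\cdot\nabla w,\\
\mu:=\partial_sw^\circ,\qquad p:=(\nabla Z)^\circ,\qquad H:=\tfrac12(\nabla^2Z)^\circ .
\end{gather*}
The normalization of $w$ removes $\Delta w$ from the equation for $\phi$. Indeed, \eqref{nw} gives
\begin{align}
\e^2\mc T\phi&=\Delta\phi+\nabla(w+\phi)\cdot\nabla\phi-\e^2S,& S&:=W-\e\nabla(w+\phi)\cdot\nabla w-\e\gamma r^2w,\label{phi}\\
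\mc TZ&=\mu Z+\e Q-P,& Q&:=\Delta Z-|\nabla Z|^2/Z+\gamma r^2wZ.\label{Z}
\end{align}
Evaluating \eqref{Z} and its first two derivatives at $z=0$, we obtain
\begin{equation}\label{mod}
\begin{gathered}
\mu=P^\circ-\e Q^\circ,\qquad \partial_sp=(\mu-\tfrac12)p+\e(\nabla Q)^\circ-(\nabla P)^\circ,\\
\partial_sH=(\mu-1)H-4\e H^2+\e Q'-\tfrac12(\nabla^2P)^\circ,
\end{gathered}
\end{equation}
where $Q':=\frac12(\nabla^2Q)^\circ+4H^2$. Apart from the term with $\gamma$, the matrix $Q'$ is a polynomial in $p$, $H$, $(\nabla^3Z)^\circ$ and $(\nabla^4Z)^\circ$. Each of its monomials contains an entry of $p$ or of $(\nabla^4Z)^\circ$.

\section{Functional setup}\label{S3}

\noindent We use the pointwise quantities
\[
|f|_{j,k}:=\sum_{i=j}^k\jb z^i|\nabla^if|=\sum_{i=j}^k\rho^i|\nabla_x^if|,\qquad E:=\e^{7/8}\jb z^{1/8}+\sigma\rho .
\]
A smooth solution with $n>0$ is \emph{$K$-regular} at a given time, with respect to a given center, if for all $z$
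\begin{align}
&\jb z^2W+|w|_{1,5}+|\phi|_{1,5}+\sigma\rho|w|\le K,\qquad K^{-1}I\le H\le KI,\tag{R1}\label{R1}\\
&|Z|_{3,5}\le K\jb z^2E,\tag{R2}\label{R2}\\
&|\phi|_{1,5}\le K\e^2\jb z,\tag{R3}\label{R3}\\
&|p|+|P^\circ-1|\le K(\e+\sigma r).\tag{R4}\label{R4}
\end{align}
We also need a smooth squared distance $\varpi$ from $x_*$. On $\R^3$ put $\varpi=|x-x_*|^2$. On $\TT^3$ let $\varpi$ be a fixed smooth periodic function of $x-x_*$ that equals $|x-x_*|^2$ for $|x-x_*|\le1$ and is comparable to it on the cell.

\begin{lemma}\label{Tay}
Assume \eqref{R1} and \eqref{R2}, and let $\e+\sigma r$ be small depending on $K$. Then, with constants depending on $K$,
\begin{gather}
Z=1+p\cdot z+Hz\cdot z+\mc R,\qquad |\mc R|_{0,5}\lesssim\jb z^2E,\qquad Z\lesssim\jb z^{17/8},\label{taylor}\\
Z\simeq\jb z^2\ \text{ for }|z|\le\e^{-7},\qquad |D|\lesssim\jb z^{-1}+E\lesssim\jb z^{-1}+\e^{4/3}\jb z+\sigma\rho,\label{D}\\
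|\gamma r^2w|_{0,5}\lesssim\sigma\rho\jb z^{-2},\qquad |S|_{0,4}\lesssim\jb z^{-2}.\label{Sb}
\end{gather}
\end{lemma}

\begin{proof}
Integration of \eqref{R2} along rays gives \eqref{taylor}, and \eqref{Sb} follows from \eqref{R1}. By \eqref{taylor}, $Z\simeq\jb z^2$ where $|z|$ is large and $E$ is small. The bound $|\nabla\log Z|\le K\jb z^{-1}$ extends this to bounded $z$ and to bounded dilates of that region, hence to $|z|\le\e^{-7}$. On this set we estimate $D$ from
\begin{equation}\label{ZD}
2ZD=2+p\cdot z+2\mc R-z\cdot\nabla\mc R .
\end{equation}
Outside it we have $|D|\lesssim1\le E$. The last inequality in \eqref{D} follows from Young's inequality, since $\e^{3/4}\jb z^{1/8}=(\e^{4/3}\jb z)^{9/16}\jb z^{-7/16}$.
\end{proof}

\section{Linear theory}\label{S4}

\subsection{The equation for the chemical potential}
Consider
\[
\mc Lf:=\Delta f+b\cdot\nabla f-\e^2\mc Tf .
\]
In our applications $z\cdot b\approx-2$ for large $z$, so the radial part of $\Delta+b\cdot\nabla$ is close to the one-dimensional Laplacian. A localized source should therefore produce linear growth. We prove this without any symmetry of $b$.

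\begin{proposition}\label{Lip}
For every $K\ge1$ there are $C,\omega>0$ with the following property. Let $0<\e\le1$, $k\in\{4,5\}$ and $A,B\ge0$. Let $f$ be a smooth solution of $\mc Lf=F$ on $\Omega$ for $s\in[s_0,s_1]$, with $\sup|f|_{1,1}<\infty$ and $\sigma r\le K$. Assume that
\begin{gather*}
|b|_{0,k-1}\le K\jb z^{-1},\qquad |2+z\cdot b|\le K(\jb z^{-1}+\e^{4/3}\jb z+\sigma\rho),\\
|F|_{0,k-1}\le A(\jb z^{-2}+\e^{2/3}\jb z^{-1}),\qquad |f(s_0)|_{1,k}\le B\jb z .
\end{gather*}
Then $|f(s)|_{1,k}\le C\lambda(s)\jb z$, where $\lambda(s):=A+Be^{-\omega(s-s_0)}$.
\end{proposition}

\begin{proof}
We may assume $A>0$. Write $R=|z|$. By Young's inequality, and by $|b|\le K$ for $R\le1$, there is $C_1$ such that
\begin{gather*}
|F|\le C_1A(\jb R^{-2}+\e^2R),\qquad (2+z\cdot b)/R\ge-C_1(\jb R^{-2}+\e^2R+\sigma r),\\
(2+z\cdot b)/R-\tfrac12\e^2R\le\kappa:=C_1(R^{-2}+\sigma r)-\tfrac14\e^2R\quad\text{for }R\ge1 .
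\end{gather*}

\emph{Step 1: removing the localized source.} Let $M=C_1+1$ and $\Gamma=\int_0^R(e^{M\arctan\xi}-1)\,d\xi$. Then $0\le\Gamma'\le C$ and $\Gamma''=M\jb R^{-2}(1+\Gamma')$. Hence
\[
\mc L\Gamma\ge M\jb R^{-2}-C(\e^2R+\sigma r).
\]
On the torus we multiply $\Gamma$ by a fixed cutoff in $x-x_*$ and periodize. This costs $O(r)$, so the inequality persists. Thus $g_\pm:=A\Gamma\pm f$ satisfy
\begin{equation}\label{sub}
\mc Lg_\pm\ge-CA(\e^2|z|+\sigma r).
\end{equation}
The function $\mc O(s,R):=\max_{|z|\le R}g_++\max_{|z|\le R}g_-$ satisfies
\[
\osc_{B_R}f\le\mc O\le\osc_{B_R}f+CAR.
\]

\emph{Step 2: the oscillation.} For $R\geq1$ and a constant $M'\ge1$ chosen below, put
\[
\Theta(s,R):=M'+\int_1^R\exp\big(M/\xi-\sigma Mr\xi\big)\,d\xi,\qquad \Lambda:=\sup_{s,\,R\ge1}\frac{\mc O}{\lambda\Theta}.
\]
We claim that $\Lambda\le C$. On $\R^3$ the quotient is at most $C$ for large $R$, because $f$ grows at most logarithmically. On $\TT^3$ the function $\mc O$ is independent of $R$ for $R\ge6/r$. We may therefore assume that $\Lambda$ is attained at a point $(s,R)$ with $\sigma rR\le\max\{6,K\}$. In this range $\partial_R\Theta\simeq1$. There are three cases.

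(a) Let $s\le s_0+\e^2$. Since $\mc L\jb z\le C$ and $|F|\le2A$, the maximum principle gives
\[
|f-f^\circ(s_0)|\le(A+B)\big(\jb z+C\e^{-2}(s-s_0)\big).
\]
Hence $\Lambda\le C$.

(b) Let $s>s_0+\e^2$ and $R=1$. Put $m=e^\omega\Lambda\lambda(s)(M'+e^M)$. The function $m-f(s',z)+f(s',z')$ is nonnegative on $[s-\e^2,s]\times B_2\times B_2$, and it equals $m$ for $z=z'$. In the time $s'/\e^2$ it solves a heat equation in six space variables, with bounded drift and with source $O(A)$. By the Harnack inequality it is at least $c_0m-CA$ on $\{s\}\times B_1\times B_1$, where $c_0=c_0(K)\in(0,1)$. Therefore
\[
\Lambda\lambda M'=\mc O(s,1)\le(1-c_0)e^\omega\Lambda\lambda(M'+e^M)+CA .
\]
We fix $M'$ so large that $(1-c_0)(M'+e^M)\le(1-\frac{c_0}2)M'$. For small $\omega$ we obtain $\Lambda\le C$.

(c) Let $s>s_0+\e^2$ and $R>1$. Choose maximum points $z_\pm$ of $g_\pm(s)$ in $\overline B_R$ of least modulus. On the torus they lie in the cell. If $|z_\pm|<R$, then $\mc Lg_\pm\le-\e^2\partial_sg_\pm$ at $z_\pm$. If $|z_\pm|=R$, then the tangential gradient vanishes, the spherical Laplacian is nonpositive, and $\partial_Rg_\pm\ge0$. In that case
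\[
\mc Lg_\pm\le(\partial_R^2+\kappa\partial_R-\e^2\partial_s)g_\pm\quad\text{at }z_\pm .
\]
For $R'$ near $R$, set $z_\pm(R')=z_\pm$ in the first case and $z_\pm(R')=R'z_\pm/R$ in the second. The function $g_+(s',z_+(R'))+g_-(s',z_-(R'))$ lies below $\Lambda\lambda\Theta$ and touches it at $(s,R)$. With \eqref{sub}, this gives
\[
-CA(\e^2R+\sigma r)\le\Lambda(\partial_R^2+\kappa\partial_R-\e^2\partial_s)(\lambda\Theta).
\]
We have $\partial_R^2\Theta=-M(R^{-2}+\sigma r)\partial_R\Theta$, $\partial_s\Theta\ge0$ and $\lambda'\ge-\omega\lambda$. Take $\omega\le\frac12$ so small that $\omega\Theta\le\frac18R\,\partial_R\Theta$ in the range considered. Then the right side is at most $-\Lambda\lambda(\frac18\e^2R+\sigma r)\partial_R\Theta$. Again $\Lambda\le C$.

We have shown that $\osc_{B_R}f(s)\le C\lambda(s)R$ for all $R\ge1$.

\emph{Step 3: derivatives.} Fix $(t,x)$, and let $\rho$, $z$ and $\lambda$ denote the values there. Rescale the cylinder $[t-\e^2\rho^2,t]\times B_{\rho/2}(x)$, truncated at the initial time, to unit size. We obtain a heat equation whose drift is $O(1)$ and whose source is $O(\lambda\jb z)$, both in $C^{k-1}$.

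Since $\lambda/r$ increases with time, the spatial oscillation of $f$ on each time slice is $O(\lambda\jb z)$. If the cylinder reaches the initial time, the derivatives of order $1,\dots,k$ there obey the same bound. Testing the equation with a bump function shows that a weighted spatial mean of $f$ varies by $O(\lambda\jb z)$. So the oscillation on the whole cylinder is $O(\lambda\jb z)$. The interior gradient estimate, applied successively to the derivatives of $f$ of order less than $k$, completes the proof.
\end{proof}

\subsection{The equation for the signal}
For $k\in\{3,4,5\}$ and a vector field with $|b|\le2K$, put
\[
\mc M_k:=\mc T+\tfrac k2-\mu-\e(\Delta+b\cdot\nabla),\qquad h_j:=(1+\varpi/r^2)^{(2+j-k)/2}\simeq\jb z^{2+j-k}.
\]

\begin{lemma}\label{Bar}
Let $|\mu-1|\lesssim\e+\sigma r$, with $\e+\sigma r$ small. Then $\mc M_kh_{1/8}\ge\frac1{20}h_{1/8}$. If $\sigma=1$, then also $\mc M_k\big((2-\sqrt r)rh_1\big)\ge-C\e h_{1/8}$.
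\end{lemma}

\begin{proof}
We have $0\le\mc T\log(1+\varpi/r^2)\le1$, and $2+j-k\le0$ for $j\le1$. Hence $\mc M_kh_j\ge(\frac j2-C\e-C\sigma r)h_j$, which gives the first claim. For the second, use $\mc Tr=-r/2$, $\mc T(2-\sqrt r)=\sqrt r/4$ and $rh_1\lesssim h_{1/8}$.
\end{proof}

\section{Nonlinear estimates}\label{S5}

\subsection{The shape of the core}
The time derivative of $\phi^\circ$ is hard to control, so we work with an average of $\phi$. Let $G:=\exp(-\e^2\varpi/4r^2)$, and define
\[
d\nu:=\frac{WG\,dz}{\int WG\,dz},\qquad\bar\phi:=\int\phi\,d\nu,\qquad q:=\log P^\circ+\bar\phi-\phi^\circ,\qquad N:=e^qH^{-1}.
\]
Since $q=w^\circ+\bar\phi-s$, equations \eqref{mod} give
\begin{align}
\partial_sq&=\mu-1+\partial_s\bar\phi=P^\circ-1-\e Q^\circ+\partial_s\bar\phi,\label{q}\\
\partial_sN&=(\partial_s\bar\phi)N+4\e e^qI-e^qH^{-1}\big(\e Q'-\tfrac12(\nabla^2P)^\circ\big)H^{-1}.\label{N}
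\end{align}
In the variables $(t,x)$, equation \eqref{phi} reads $\e^2\partial_t\phi=n^{-1}\nabla\cdot(n\nabla\phi)-\e^2r^{-2}S$. Using \eqref{nw} and integrating by parts, we find that $\e^2(\partial_t\bar\phi)\int nG\,dx$ equals
\[
-\int(\e^2r^{-2}S+\nabla\psi\cdot\nabla\phi)nG\,dx+\int(\phi-\bar\phi)\,n\big(\e^2\partial_tG+\Delta G+(1-\e^3)\nabla w\cdot\nabla G\big)dx .
\]
Multiples of $G$ in the last bracket do not contribute. In similarity variables we therefore have
\begin{equation}\label{mean}
\partial_s\bar\phi=-\int\big[S+\e^{-2}\nabla\psi\cdot\nabla\phi+(\phi-\bar\phi)\mc E\big]d\nu .
\end{equation}
Here $\mc E=(1-\e^3)D$ if $\sigma=0$ or $|x-x_*|<1$. Under \eqref{R1}, $|\mc E|\lesssim\jb{\e z}^2$ everywhere.

For positive definite $N$ put
\begin{equation}\label{beta}
\beta(N):=\frac{\pi^{3/2}\sqrt{\det N}}{\int_{\mathbb S^2}(N^{-1}\xi\cdot\xi)^{-1}d\xi},\qquad\Phi(N):=4I-\beta(N)N .
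\end{equation}

\begin{lemma}\label{Red}
Assume \eqref{R1}--\eqref{R3} and $|P^\circ-1|\le\frac12$, with $\e+\sigma r$ small. Then
\[
|\phi-\bar\phi|\lesssim\e\jb{\e z},\qquad|\partial_s\bar\phi|+|\partial_sN|\lesssim\e+\sigma r .
\]
If moreover \eqref{R4} holds and $\sigma r\le\e^2$, then
\[
\partial_s\bar\phi=-\e\beta(N)+O(\e^{3/2}),\qquad\partial_sN=\e\Phi(N)+O(\e^{3/2}).
\]
\end{lemma}

\begin{proof}
By \eqref{D} and \eqref{R3}, $W\simeq\jb z^{-2}$ for $|z|\le\e^{-3/2}$. Hence
\begin{equation}\label{nu}
d\nu\lesssim(\e+\sigma r)\jb z^{-2}e^{-c\e^2|z|^2}dz .
\end{equation}
In particular, all moments of $\jb{\e z}$ are bounded and $\int\jb z^{-2}d\nu\lesssim\e+\sigma r$. We also have $|\phi-\phi^\circ|\lesssim\e\jb{\e z}$ and $|\nabla\phi|+|\nabla\psi|\lesssim\e^2$. The first claims now follow from \eqref{Sb}, \eqref{mean} and \eqref{N}.

Under the additional hypotheses, the region $|z|\ge\e^{-3/2}$ contributes exponentially little. By \eqref{D} and \eqref{nu},
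\begin{equation}\label{Dav}
\int|D|\jb{\e z}^2d\nu\lesssim\e^{3/4}.
\end{equation}
Thus $\partial_s\bar\phi=-\int W\,d\nu+O(\e^{3/2})$. Put $W_H:=(1+Hz\cdot z)^{-1}$. For $|z|\le\e^{-3/2}$,
\begin{equation}\label{WH}
\frac W{W_H}=\frac{P^\circ e^{\phi-\phi^\circ}}{1+W_H(p\cdot z+\mc R)}=1+O(\e^{1/2}).
\end{equation}
Integration in polar coordinates gives
\begin{equation}\label{int}
\e\int_{\R^3}W_He^{-\frac{\e^2|z|^2}4}dz=\sqrt\pi\int_{\mathbb S^2}\frac{d\xi}{H\xi\cdot\xi}+O(\e),\quad \int_{\R^3}W_H^2e^{-\frac{\e^2|z|^2}4}dz=\frac{\pi^2}{\sqrt{\det H}}+O(\e).
\end{equation}
These expansions also hold after one differentiation in $H$. It follows that $\int W\,d\nu=\e\beta(H^{-1})+O(\e^{3/2})$. Finally, $q=O(\e)$, $Q'=O(\e^{7/8})$ and $(\nabla^2P)^\circ=O(\e^2)$. Inserting these bounds into \eqref{N} finishes the proof.
\end{proof}

\subsection{Trapping}

\begin{proposition}\label{Trap}
For every $K_0\ge1$ there are $K,\e_1,r_1>0$ with the following property. Let $\e\le\e_1$. Suppose that a solution on $\TT^3$ is $K_0$-regular at time $t_0$ with respect to $(T_0,x_0)$, and that $r_0:=\sqrt{T_0-t_0}\le r_1$. Then there is a center with
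\begin{equation}\label{adm}
|T-T_0|\le r_0^2/2,\qquad|x_*-x_0|\le r_0,
\end{equation}
such that the solution exists on $[t_0,T)$ and is $K$-regular there with respect to $(T,x_*)$.
\end{proposition}

\begin{proof}
We denote by $C_0$ constants that depend only on $K_0$. The symbol $o(1)$ refers to $\e+r_0\to0$.

Consider a center satisfying \eqref{adm}, and put $\zeta=(x_*-x_0)/r_0$ and $\ell^2=(T-t_0)/r_0^2$. At time $t_0$, passing to this center replaces $Z$ by $Z(\zeta+\ell z)/Z(\zeta)$ and $P^\circ$ by $\ell^2P(\zeta)/Z(\zeta)$. On the unit ball, $Z=1+Hz\cdot z+o(1)$ in $C^2$ and $P=1+o(1)$. This has three consequences at time $t_0$:
\begin{itemize}
\item \eqref{R1}--\eqref{R3} hold with constant $C_0$ for all centers \eqref{adm};
\item one of these centers has $p=0$ and $P^\circ=1$;
\item any such center with $|p|+|P^\circ-1|=o(1)$ satisfies \eqref{adm} strictly.
\end{itemize}

Let $K_1$ be large depending on $K_0$. Call $t_1\ge t_0$ \emph{good} if the solution exists on $[t_0,t_1]$ and there is a center \eqref{adm}, with $T>t_1$, that has the following two properties. First, $p=0$ and $P^\circ=1$ at time $t_1$. Second, on $[t_0,t_1]$ the bounds \eqref{R1} and \eqref{R2} hold with constant $K_1$, and
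\begin{equation}\label{weak}
|\phi|_{1,5}\le\e^{3/2}\jb z,\qquad|P^\circ-1|\le\tfrac12 .
\end{equation}
The time $t_0$ is good. We fix a good time $t_1$ and improve these bounds. Implicit constants may depend on $K_1$.

\emph{Step 1: \eqref{R3} and \eqref{R4}.} By Lemma \ref{Tay} and \eqref{weak}, Proposition \ref{Lip} applies to \eqref{phi} with $b=\nabla(w+\phi)$, $k=5$ and $A+B\lesssim\e^2$. So $|\phi|_{1,5}\lesssim\e^2\jb z$.

Lemma \ref{Red} and \eqref{q} now give $\partial_sq=e^q-1+O(\e+r)$. Moreover $|q|\le1$, and $q=O(\e)$ at $t_1$. Integrating backward from $t_1$, we obtain $|q|\lesssim\e+r$. Hence $|P^\circ-1|+|\mu-1|\lesssim\e+r$. In the same way, $\partial_sp=(\mu-\frac12)p+O(\e)$ gives $|p|\lesssim\e$. This improves \eqref{weak} and \eqref{adm}.

\emph{Step 2: the Hessian.} The $s$-interval on which $r\ge\e^2$ has length at most $4|\log\e|$. By Lemma \ref{Red}, $N$ changes there by $O(\e|\log\e|+r_0)$. Afterwards it solves $N'=\Phi(N)+O(\e^{1/2})$ in the time $\e s$. Lemma \ref{ODE} yields $C_0^{-1}I\le H\le C_0I$.

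\emph{Step 3: \eqref{R2}.} Differentiate \eqref{Z} $k$ times, $3\le k\le5$. We have $|Z|_{0,5}\lesssim Z\lesssim\jb z^{17/8}$ and $|P|_{1,5}\lesssim\e^2\jb z^{-1}Z$. With $b=2\nabla w$, it follows that
\[
|\mc M_k\nabla^kZ|\lesssim\e Z\jb z^{-2-k}+\e^2Z\jb z^{-1-k}\lesssim\e h_{1/8}.
\]
By Lemma \ref{Bar}, the function $C_0\big(\e^{7/8}h_{1/8}+(2-\sqrt r)rh_1\big)$ is a barrier for each component of $\pm\nabla^kZ$. So \eqref{R2} holds with constant $C_0$.

\emph{Step 4: \eqref{R1}.} By Step 1, $|\phi|_{1,5}\le1$ and $P\le2$ for $\jb z\le2\e^{-3/2}$. By Steps 1--3 and Taylor's formula, there is $\rho_1=\rho_1(K_0)\in(0,1)$ such that
\[
\jb z^2W+|w|_{1,5}\le C_0\quad\text{for }\jb z\le2\e^{-3/2},\ \rho\le2\rho_1 .
\]
At all other points the solution has too little time to change, as we now show.

Fix $(t,x)$ and $t'\in[t_0,t]$ with $h:=(t-t')/\rho^2\le1$. Rescale $[t',t]\times B_{\rho/2}(x)$ by $\rho$ in space and by $\rho^2$ in time. Each first derivative $f$ of $w$ or of $\phi$ then solves
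\[
\partial_tf=\varkappa\Delta f+F_1+\varkappa F_2,
\]
with $\varkappa=\e$ for $w$ and $\varkappa=\e^{-2}$ for $\phi$. Here $f$ and $F_1$ are $O(1)$ in $C^4$, and $F_2$ is $O(1)$ in $C^3$. Multiply by a cutoff and apply Duhamel's formula. The derivatives of $f$ up to order four at $(t,x)$ are then bounded by an absolute multiple of $\|f(t')\|_{C^4}$, plus $O(h+\sqrt{\varkappa h})$.

If $\jb z\ge\e^{-3/2}$, let $t'$ be the first time in $[t_0,t]$ at which this inequality holds at $x$. Then $h\le2\e^3$. We obtain $|\phi|_{1,5}\le C_0$, and also $|w|_{1,5}\le C_0$ if $\rho\le\rho_1$. By \eqref{nw},
\begin{equation}\label{logn}
|\partial_t\log n|\lesssim\e^{-2}\rho^{-2}.
\end{equation}
So $\log n$ changes by $O(\e)$ on $[t',t]$, and $\rho^2n=\jb z^2W\le C_0$ if $\rho\le\rho_1$.

If $\rho\ge\rho_1$, we estimate $w$ with $t'=t_0$, so that $h\lesssim r_0^2$. This gives $|w|_{1,5}\le C_0$. The bound $\rho|\nabla_x\log n|\le C_0$ then extends $\rho^2n\le C_0$ to this region.

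Finally, $|\partial_tw|\lesssim1$ where $|x-x_*|=1$, so $|w|\le C_0$ there. Integration of $\nabla w$ gives $|w|\le C_0(1+|\log\rho|)$. Thus \eqref{R1} holds with constant $C_0$.

\emph{Step 5: continuation.} Choose $K_1$ larger than twice the constants $C_0$ above. Then all inequalities in the definition of a good time are strict. Since $H>0$, the implicit function theorem preserves the conditions $p=0$, $P^\circ=1$ when $t_1$ is increased slightly. So every good time is followed by larger good times.

Let $t^*$ be the supremum of the good times, and let $(T,x_*)$ be a limit of the corresponding centers. The improved bounds hold on $[t_0,t^*)$ for this center. If $T>t^*$, the solution extends beyond $t^*$ and $t^*$ is good, which is impossible. Hence $T=t^*$.
\end{proof}

\section{Construction of the profile and universality}\label{S6}

\subsection{Generic data are trapped}

\begin{proposition}\label{Enter}
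Let $f,g,x_0,T_0$ be as in Theorem \ref{Univ}. There is $K_0$ with the following property. For every small $r_0>0$ and all $\e\le\e(r_0)$, the solution with $(u_0,v_0)=(\tau^{1/3}f,g)$ is $K_0$-regular at $t_0=T_0-r_0^2$ with respect to $(T_0,x_0)$.
\end{proposition}

\begin{proof}
\emph{The limit solution.} Let $M=\int f$ and $Y=e^{-g}-e^{-g(x_0)}$. Then $Y\simeq|x-x_0|^2$ and $2Y-(x-x_0)\cdot\nabla_xY=O(|x-x_0|^3)$. The problem
\[
\partial_t\hat w=\hat n:=Me^{\hat w}\Big/\int e^{\hat w},\qquad\hat w(0)=g,
\]
is solved by $\hat w=-\log(m(t)+Y)$, where $m(0)=e^{-g(x_0)}$ and $m'=-M/\int(m+Y)^{-1}$. Separation of variables shows that $m$ vanishes at the time $T_0$ in \eqref{T0}.

In three dimensions $1/Y$ is integrable, and $\int(m+Y)^{-1}=\int Y^{-1}+O(\sqrt m)$. Hence $m\simeq r^2$ and $-r^2m'/m=1+O(r)$. For the pair $(\hat n,\hat w)$ we therefore have
\[
Z=1+Y/m,\qquad\nabla\phi=0,\qquad p=0,\qquad P^\circ=1+O(r).
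\]
Uniformly on $[0,T_0)$, this pair satisfies \eqref{R1}, $|Z|_{3,5}\lesssim\jb z^2\rho$ and $|D|\lesssim\jb z^{-1}+\rho$.

\emph{Convergence on $[0,t_0]$.} In this paragraph constants may depend on $t_0$. The function $\zeta=ne^{-w}$ solves
\[
\e^2\partial_t\zeta=\Delta\zeta+(1+\e^3)\nabla w\cdot\nabla\zeta-\e^2(e^w\zeta-\e|\nabla w|^2-\e\gamma w)\zeta .
\]
As long as $\|w-\hat w\|_{C^5}\le1$, the maximum principle bounds $\zeta$. Parabolic estimates in the time $t/\e^2$ then bound it in $C^5$, so the last term is $O(\e^2)$ in $C^4$. By the Harnack inequality on $\TT^3$, the oscillation of $\zeta$ decreases by a fixed factor over each time interval of length $\e^2$, up to an error $O(\e^2)$. Therefore
\begin{equation}\label{layer}
\|\nabla\zeta\|_{C^4}+\Big\|n-Me^w\Big/\int e^w\Big\|_{C^5}\lesssim e^{-ct/\e^2}+\e^2,
\end{equation}
where we also used $\int n=M/(1-\e^3)$. The heat semigroup is contractive on $C^5$. So Gronwall's inequality for the first equation in \eqref{nw} gives $\|w-\hat w\|_{C^5}\lesssim\e$. For small $\e$ these bounds thus hold up to $t_0$.

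\emph{Conclusion.} For $\e\le\e(r_0)$, the solution obeys on $[T_0/2,t_0]$ the bounds \eqref{R1}, \eqref{R2}, \eqref{R4} and $|D|+|z\cdot\nabla\phi|\lesssim\jb z^{-1}+\rho$, with constants independent of $r_0$. Estimate \eqref{layer} on $[0,T_0/2]$ gives \eqref{R3} at time $T_0/2$, again independently of $r_0$. Proposition \ref{Lip}, applied to \eqref{phi}, propagates \eqref{R3} to $t_0$.
\end{proof}

\subsection{A Liouville theorem}

\begin{proposition}\label{Liou}
For every $K$, the following holds if $\e$ is small enough. Let $J=\R$ or $J=(-\infty,s_1]$. Consider two solutions on $\R^3$ that are $K$-regular for all $s\in J$ with respect to the same center. If $J\neq\R$, assume that they have the same $p$ and $P^\circ$ at $s_1$. Then they have the same $W$ and $Z$.
\end{proposition}

\begin{proof}
Here $o(1)$ refers to $\e\to0$. By Lemmas \ref{Red} and \ref{ODE}, both solutions satisfy $N=aI+o(1)$ on $J$. They also satisfy
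\[
\mc T\log Z=\mu-\mc Tw=1+O(\e)+O(\jb z^{-2}).
\]
Integrating at fixed $x$ from the time when $|z|=1$, we find
\begin{equation}\label{Zlow}
Z\gtrsim\jb z^{2-C\e}\gtrsim\jb z^2\jb{\e^2z}^{-1/8}.
\end{equation}
Write $\delta f=f_1-f_2$ for differences, and define the finite quantities
\begin{gather*}
X_Z:=\sup\jb z^{-17/8}|\delta Z|_{3,4},\qquad X_\phi:=\sup\jb z^{-1}|\delta\phi|_{1,4},\\
X:=\sup\big(|\delta H|+|\delta p|+|\delta P^\circ|\big)+\e^{-3/4}X_Z+\e^{-1}X_\phi .
\end{gather*}
It suffices to show that $X\le o(1)X$.

\emph{Step 1: preliminary bounds.} By Taylor's formula,
\[
|\delta\mc R|_{0,4}\lesssim\e^{1/2}X\jb z^2\jb{\e^2z}^{1/8},\qquad|\delta Z|_{0,4}\lesssim X\jb z^2\jb{\e^2z}^{1/8}.
\]
We combine this with \eqref{Zlow}, \eqref{ZD} and the identity $\nabla\delta\log Z=(\nabla\delta Z+\delta Z\,\nabla w_2)/Z_1$. The result is
\begin{equation}\label{d1}
|\delta\log Z|_{0,4}\lesssim X\jb{\e^2z},\qquad|\delta D|\lesssim X(\jb z^{-1}+\e^{1/2})\jb{\e z}.
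\end{equation}
Since $|\delta\log P|_{0,4}\lesssim X\jb{\e z}$, we also have
\begin{equation}\label{d2}
|\delta W|_{0,4}+|\delta S|_{0,3}\lesssim X\jb z^{-2}\jb{\e z},\qquad|d\nu_1-d\nu_2|\lesssim\e X\jb z^{-2}\jb{\e z}G\,dz .
\end{equation}

\emph{Step 2: the chemical potential.} Let $b=\nabla(w_1+\phi_1+\phi_2)$. Equation \eqref{phi} gives
\[
\mc L\delta\phi=F:=\e^2\delta S-\nabla\delta w\cdot\nabla\phi_2 .
\]
We have $|\phi_2|_{1,5}\lesssim\min\{1,\e^2\jb z\}$. So \eqref{d1} and \eqref{d2} imply $|F|_{0,3}\lesssim\e^2X\jb z^{-1}$. Apply Proposition \ref{Lip} with $k=4$ and $A\simeq\e^{4/3}X$, and let $s_0\to-\infty$. This yields
\begin{equation}\label{d3}
X_\phi\lesssim\e^{4/3}X,\qquad|\delta(\phi-\bar\phi)|\lesssim\e^{1/3}X\jb{\e z},\qquad|\delta P|_{1,4}\lesssim\e^{4/3}X\jb z^{17/8}.
\end{equation}
The second bound uses \eqref{d2}. The third uses $\nabla P=P\nabla\phi$ and $P\lesssim\jb z^{1/8}$.

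\emph{Step 3: the unstable directions.} Take differences in \eqref{mean}. The term $S-W$ contributes $O(\e^2X)$, and the term $\e^{-2}\nabla\psi\cdot\nabla\phi$ contributes $O(\e^{4/3}X)$. In the last term, the difference of $\phi-\bar\phi$ contributes $O(\e^{1/3+3/4}X)$ by \eqref{d3} and \eqref{Dav}. The differences of $D$ and of $\nu$ contribute $O(\e^{3/2}X)$. Thus
\begin{equation}\label{d4}
\delta\partial_s\bar\phi=-\delta\!\int W\,d\nu+O(\e^{13/12}X)=O(\e X).
\end{equation}
By \eqref{d3}, $\delta P^\circ=\delta q+O(\e^{1/3}X)$. So \eqref{q} and \eqref{mod} give
\[
\partial_s\delta q=\delta q+O(\e^{1/3}X),\qquad\partial_s\delta p=\tfrac12\delta p+O(\e X).
\]
Integrate backward from $s_1$, or from $+\infty$ if $J=\R$. We obtain
\begin{equation}\label{d5}
|\delta q|+|\delta P^\circ|+|\delta\mu|+|\delta p|\lesssim\e^{1/3}X .
\end{equation}

\emph{Step 4: the Hessian.} By \eqref{WH}, \eqref{d3} and \eqref{d5},
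\[
\delta W=\delta(W_H)+O(\e^{1/3}X\jb z^{-2}\jb{\e z})\quad\text{for }|z|\le\e^{-3/2}.
\]
Hence \eqref{d4} and the $C^1$ expansions \eqref{int} give $\delta\partial_s\bar\phi=-\e\,\delta\beta(N)+o(\e)X$. The structure of $Q'$ gives $\delta Q'=o(1)X$. With \eqref{d3} and \eqref{d5}, equation \eqref{N} becomes
\[
\partial_s\delta N=\e\,\delta\Phi(N)+o(\e)X=\e\,\Phi'(aI)\,\delta N+o(\e)X .
\]
By Lemma \ref{ODE}, $\Phi'(aI)$ is negative definite. Integration from $-\infty$ gives $|\delta N|\le o(1)X$. By \eqref{d5}, also $|\delta H|\le o(1)X$.

\emph{Step 5: higher derivatives.} Equation \eqref{Z} implies the exact identity
\[
\mc T\delta Z=\mu_1\delta Z+\delta\mu\,Z_2+\e\big(\Delta\delta Z+\nabla(w_1+w_2)\cdot\nabla\delta Z+(\nabla w_1\cdot\nabla w_2)\delta Z\big)-\delta P .
\]
Differentiate it $k=3,4$ times and use \eqref{R1}, \eqref{R2}, \eqref{d3} and \eqref{d5}. With $\mu=\mu_1$ and $b=\nabla(w_1+w_2)$ we obtain $|\mc M_k\nabla^k\delta Z|\lesssim\e Xh_{1/8}$. By Lemma \ref{Bar}, the function $(C\e X+X_Ze^{-(s-s_0)/20})h_{1/8}$ is a barrier for $s\ge s_0$. Letting $s_0\to-\infty$ gives $X_Z\lesssim\e X$.

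Steps 2--5 show that $X\le o(1)X$. Hence $X=0$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}(i) and Theorem \ref{Univ}}
Let $(f,g)$ be as in Theorem \ref{Univ}. By Propositions \ref{Enter} and \ref{Trap}, there is $K$ such that for all small $\e$ the solution is $K$-regular on some $[t_0,T)$. Since $r_0$ can be taken arbitrarily small, $(T,x_*)\to(T_0,x_0)$ as $\e\to0$. In the original time this is \eqref{T0}.

Fix such an $\e$, and let $s_j\to\infty$. By parabolic estimates, a subsequence of $(W,Z)(\cdot+s_j)$ converges in $C^\infty_{\rm loc}$. The terms with $\gamma$ vanish in the limit by \eqref{Sb}. The limit therefore comes from a solution on $\R^3$ that is $K$-regular for all $s\in\R$. Its translates in $s$ and its rotations have the same property. For small $\e$, Proposition \ref{Liou} shows that the limit is a stationary radial pair $(W_*,Z_*)$, independent of the sequence. By \eqref{mod}, the corresponding $\mu$ is a constant $\mu_*$. Thus
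\[
U_\tau(y):=(\tau-1)W_*(y/\e),\qquad V_\tau(y):=-(1-\e^3)\log Z_*(y/\e),\qquad c_\tau:=(1-\e^3)\mu_*
\]
define a solution \eqref{SS}.

We define the profile by this procedure for one fixed datum, say $f=1$ and $g=\sum_i\cos x_i$ with $\gamma=0$. It is $K_*$-regular for an absolute constant $K_*\ge2$. For any other datum, apply Proposition \ref{Liou} with the constant $\max\{K,K_*\}$. It shows that the limit is this same profile when $\e$ is small. The decay in \eqref{R1} turns local convergence into $d(t;\cc)\to0$. This proves Theorem \ref{Univ}.

The profile satisfies $N=aI+o(1)$. So \eqref{WH} and \eqref{R1} give $W_*\to a/(a+|z|^2)$ uniformly. Its $q$ is constant, so \eqref{q} and Lemma \ref{Red} give
\[
\mu_*-1\sim\e\beta(aI)=4\e/a=(\pi/4\tau)^{1/3}.
\]
Finally, $|z|^2W_*=a+o(1)$ at $|z|=\e^{-3/2}$. Integrate \eqref{logn} from there up to the blowup time. This shows that $|z|^2W_*$ has a positive limit as $|z|\to\infty$, and that the limit is $a+o(1)$. This proves Theorem \ref{Main}(i).\qed

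\medskip
We now fix $\tau_*$ so large that for $\tau\ge\tau_*$ the profile exists, $\mu_*\le1+\frac1{40}$, and Proposition \ref{Liou} holds with $K=2K_*$.

\section{Upgrade to bounded perturbations and general domains}\label{S7}

\noindent We fix $\tau\ge\tau_*$ and return to the original time in \eqref{KS}. Constants may now depend on $\tau$ and $\Omega$. For a center $\cc$ put
\[
\theta:=T-t,\qquad\varrho:=(\theta+|x-x_*|^2)^{1/2},\qquad\mathfrak m:=\theta u+\sqrt\theta\,|\nabla v| .
\]
We use the classical bounds for the heat kernel $\mathsf k$ of $\Omega$, with Neumann conditions if there is a boundary:
\begin{equation}\label{ker}
\mathsf k_t(x,x')+\sqrt t\,|\nabla_{x,x'}\mathsf k_t(x,x')|\le Ct^{-3/2}e^{-c|x-x'|^2/t},\qquad0<t\le1 .
\end{equation}

\begin{lemma}\label{Tail}
There are $\eta_1,C_1>0$ with the following property. If $\theta_0:=T-t_0\le1$ and $d(\cdot\,;\cc)\le\eta_1$ on $[t_0,t_1]$, then on this interval
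\begin{equation}\label{t1}
u+|\nabla v|^2\le C_1(\varrho^{-2}+\theta_0^{-1}).
\end{equation}
If also $\mathfrak m(t_0)\le M(\kappa+\jb y^{-1/2})$ with $M\ge1$ and $0<\kappa\le1$, then
\begin{equation}\label{t2}
\mathfrak m\le C_1M\,\mathfrak w,\qquad\mathfrak w:=\kappa(\theta/\theta_0)^{1/4}+\jb y^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $t'\le t$ and $\theta'=T-t'$ we have
\[
\mathfrak w(t',x')\le(\theta'/\theta)^{1/4}\big(1+|x-x'|/\sqrt{\theta'}\big)^{1/2}\mathfrak w(t,x).
\]
The Gaussian in \eqref{ker} absorbs the second factor, because $t-t'\le\theta'$. Put $A_1=\sup\theta u/\mathfrak w$ and $A_2=\sup\sqrt\theta|\nabla v|/\mathfrak w$. Since $\theta u\le C$ and $\sqrt\theta|\nabla v|\le\eta_1+C\jb y^{-1}$, we have
\[
\theta^{3/2}u|\nabla v|\le(\eta_1A_1+C)\mathfrak w.
\]
Duhamel's formula therefore gives
\[
A_1\le CM+C(\eta_1A_1+C)\int_0^\infty\frac{dh}{\sqrt h\,(1+h)^{5/4}},\qquad A_2\le CM+CA_1\int_0^\infty\frac{dh}{\sqrt h\,(1+h)^{3/4}}.
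\]
For the initial term of $\nabla v$, we integrate $\nabla_x\mathsf k$ against $v(t_0,x')-v(t_0,x)$ and join $x$ to $x'$ by a path in $\Omega$ of length $O(|x-x'|)$. For small $\eta_1$ this proves \eqref{t2}.

The hypothesis of \eqref{t2} always holds with $\kappa=1$ and a fixed $M$. So $\mathfrak m\lesssim\xi^{1/2}$, where $\xi=\sqrt\theta/\hat\varrho$ and $\hat\varrho=\min\{\varrho,\sqrt{\theta_0}\}$. Suppose that $\theta u\lesssim\xi^\alpha$ with $\alpha<2$, and let $0<\alpha'\le\alpha+\frac12$ with $\alpha'\ne2$. Then
\[
u\lesssim\theta_0^{-1}+\int_{t_0}^t(t-t')^{-1/2}\theta'^{(\alpha'-3)/2}\max\{\hat\varrho,\sqrt{\theta'}\}^{-\alpha'}dt'\lesssim\theta^{-1}\xi^{\min\{\alpha',2\}}.
\]
After four such steps we have $u\lesssim\hat\varrho^{-2}$. Duhamel's formula for $v$ then gives $|\nabla v|\lesssim\hat\varrho^{-1}$.
\end{proof}

A solution is called \emph{exact} if $(u,\nabla v)$ is given by \eqref{SS} for some center.

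\begin{lemma}\label{Anc}
There is $\eta_2\in(0,\eta_1]$ with the following property. Let $(u,v)$ solve \eqref{KS} on $(-\infty,t_1]\times\R^3$ with $\gamma=0$ and $t_1<T$. If $d(\cdot\,;\cc)\le\eta_2$ and $u+|\nabla v|^2\le C_1\varrho^{-2}$, then the solution is exact.
\end{lemma}

\begin{proof}
Interior estimates give $|\nabla^ku|\le C_k\varrho^{-2-k}$ and $|\nabla^{k+1}v|\le C_k\varrho^{-1-k}$. Take $\eta_2\le U_\tau(0)/2$, so that $\theta u(t,x_*)\ge U_\tau(0)/2$. A Harnack chain along the segment from $(T-4\varrho^2,x_*)$ to $(t,x)$ then gives $u\gtrsim\varrho^{-2}$. In the variables of Section \ref{S2}, it follows that
\begin{equation}\label{frozen}
|\mc Tw|_{0,5}+|\mc T\phi|_{0,5}\le C\jb z^{-2},
\end{equation}
with $C$ independent of $\eta_2$.

By interpolation, $(W,Z)$ tends to $(W_*,Z_*)$ in $C^5_{\rm loc}$ as $\eta_2\to0$, uniformly in $s$. We may therefore shift the center, by a small amount relative to the scale at $t_1$, so that $p$ and $P^\circ$ agree with those of the profile at $t_1$. At earlier times the relative shift is smaller still. So \eqref{frozen} and the local closeness persist.

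Fix a large $R\ge\e^{-2}$, and then take $\eta_2$ small. Then $\mu\le1+\frac1{32}$. On $|z|\le R$, the bounds \eqref{R1}--\eqref{R4} hold with constant $K_*+1$. For $|z|\ge R$, integrate \eqref{frozen} at fixed $x$ from the time when $|z|=R$. The left side of the first bound in \eqref{R1} increases by at most $O(R^{-2})$. So \eqref{R1} holds with constant $2K_*$, and it implies \eqref{R3} in this region.

Moreover, $\mc T\log Z=\mu-\mc Tw$ gives $|Z|_{3,5}\le CZ\le C\jb z^{33/16}$, with $C$ independent of $R$. This implies \eqref{R2} for $|z|\ge R$ if $R$ is large. The solution is thus $2K_*$-regular, and Proposition \ref{Liou} identifies it with the profile.
\end{proof}

\begin{proposition}\label{Stab}
For every $x_0\in\Omega$ there is $\kappa>0$ with the following property. If a datum in $\mc X$ satisfies $d(0;(T_0,x_0))\le\kappa$ for some $T_0\in(0,\kappa]$, then it belongs to $\mc B_\tau(\Omega)$.
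\end{proposition}

\begin{proof}
Suppose that there are counterexamples with $\kappa=\kappa_j\to0$ and $T_0=T_{0,j}$. Fix $\eta>0$ small compared with $\eta_2$.

The function $U_\tau$ is positive and decays at infinity. Hence any center with $d(0;\cc)\le\eta_2$ satisfies $T\simeq T_{0,j}$ and $|x_*-x_0|\lesssim\sqrt{T_{0,j}}$. For such a center, \eqref{t2} holds with $\kappa=\kappa_j$ and a fixed $M$, as long as $d\le\eta_2$.

Let $t_j$ be the supremum of all $t_1$ such that $d(\cdot\,;\cc)\le\eta$ on $[0,t_1]$ for some center with $T>t_1$. We have $t_j>0$ for large $j$. Indeed, in the norm defining $d$ the datum is $o(1)$-close to a smooth pair that is constant outside a compact subset of $\Omega$, and the heat semigroup is bounded on $\mc X$. By compactness there is a center $\cc_j=(T_j,x_j)$ with $T_j\ge t_j$ and $d(\cdot\,;\cc_j)\le\eta$ on $[0,t_j)$.

We use the following observation repeatedly. Consider any sequence of these solutions and of centers, with $d\le\eta_2$ on time intervals starting at $0$. Rescale parabolically about the centers so that chosen times in these intervals, with $\theta\to0$, become $-1$. Along a subsequence, $(u,\nabla v)$ converges locally uniformly to a solution on $\R^3$ with $\gamma=0$. This limit is exact in each of the following cases:
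\begin{itemize}
\item the rescaled initial times tend to $-\infty$, by \eqref{t1} and Lemma \ref{Anc};
\item they stay bounded and $j\to\infty$, because the data converge to those of an exact solution and bounded solutions are unique.
\end{itemize}
In both cases, \eqref{t2} makes the convergence uniform in space. Finally, an exact solution that satisfies $d(\cdot\,;(0,0))\le\eta_2$ up to time $0$ must have center $(0,0)$.

Suppose that $T_j=t_j$ for some large $j$. Apply the observation to this one solution, along arbitrary times tending to $T_j$. It gives $d(t;\cc_j)\to0$, so the datum is not a counterexample.

Hence $T_j>t_j$ for all large $j$, and the solutions extend beyond $t_j$. Rescale at $t_j$. The limit is exact and is $\eta$-close to the profile at time $-1$. So its center is close to $(0,0)$ if $\eta$ is small. Scaling this center back, we obtain centers $\cc_j'$ with
\[
d(t_j;\cc_j')\to0,\qquad d(\cdot\,;\cc_j')\le\eta_2\ \text{ on }[0,t_j].
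\]
Now choose arbitrary $t_j'\in[0,t_j]$, and rescale about $\cc_j'$ at $t_j'$. Every limit is exact. If the rescaled times $t_j$ tend to $0$, its center is $(0,0)$ by the observation. If they tend to a negative number, the same follows from $d(t_j;\cc_j')\to0$. Thus $\sup_{[0,t_j]}d(\cdot\,;\cc_j')\to0$. By continuity, $d(\cdot\,;\cc_j')\le\eta$ slightly beyond $t_j$. This contradicts the definition of $t_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}\,{\rm(ii)--(iv)}]
(ii) Take a solution with data in $\mc B_\tau(\Omega)$. At a time close to $T$ it satisfies the hypotheses of Proposition \ref{Stab} strictly, with $x_0=x_*$. By continuous dependence, so do the solutions with nearby data.

(iii) Fix $x_0\in\Omega$ and a nonnegative cutoff $\chi$ that is supported in $B_1$ and equals $1$ on $B_{1/2}$. For small $T_0$ put $y=(x-x_0)/\sqrt{T_0}$ and $R=T_0^{-1/4}$. Consider the data
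\[
\lambda u_0+\chi(y/R)\,T_0^{-1}U_\tau(y),\qquad v_0+\chi(y/R)\big(V_\tau(y)-V_\tau|_{|y|=R}\big),
\]
where $\lambda$ is chosen to preserve the mass. The added density is $O(|x-x_0|^{-2})$, and the gradient of the added signal is $O(|x-x_0|^{-1})$. Both are supported in $|x-x_0|\le T_0^{1/4}$. So as $T_0\to0$ we have $\lambda\to1$, and the data converge to $(u_0,v_0)$ in $L^p\times W^{1,q}$. Also $d(0;(T_0,x_0))\to0$, so Proposition \ref{Stab} applies.

(iv) The upper bound is \eqref{t1}. For the final profile we follow the argument of \cite{MM,CS}. Interior estimates show that $u(T,x):=\lim_{t\to T^-}u(t,x)$ exists for $x\in\Omega\setminus\{x_*\}$, and that $|\partial_tu|\lesssim\varrho^{-4}$ near $x_*$. Hence, for $x$ near $x_*$,
\[
\big||x-x_*|^2u(T,x)-|y|^2\,\theta u(t,x)\big|\lesssim|y|^{-2}.
\]
Choose $t=t(x)$ so that $|y|=R$. Letting first $x\to x_*$ and then $R\to\infty$ gives the limit $L_\tau$.
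\end{proof}

\appendix
\section{An ODE result}

\noindent Let $\Phi$ be as in \eqref{beta}, and let $\mc P$ be the cone of positive definite symmetric $3\times3$ matrices.

\begin{lemma}\label{ODE}
We have $\Phi(aI)=0$, and $\Phi'(aI)$ is negative definite. For every compact $\mc K\subset\mc P$ there is a compact $\mc K'\subset\mc P$ with the following property. Given $\eta>0$, there are $\eta',t_\eta>0$ such that every curve in $\mc P$ with $N(0)\in\mc K$ and $|N'-\Phi(N)|\le\eta'$ stays in $\mc K'$ and satisfies $|N(t)-aI|\le\eta$ for $t\ge t_\eta$.
\end{lemma}

\begin{proof}
The function $\beta$ is smooth, positive, invariant under rotations, and homogeneous of degree $\frac12$. Also $\beta(\ell I)=\sqrt{\pi\ell}/4$. Hence $\beta(aI)=4/a$ and
\[
\Phi'(aI)X=-\tfrac4a\big(X+\tfrac16(\tr X)I\big).
\]
Along a solution of $N'=\Phi(N)$ the eigenvectors are fixed, and the eigenvalues obey $\ell_i'=4-\beta\ell_i$. So $\ell_{\max}/\ell_{\min}$ does not increase, and $\beta\simeq\sqrt{\tr N}$ along the orbit. The equation $(\tr N)'=12-\beta\tr N$ then bounds $\tr N$ above and below. Consequently the differences $\ell_i-\ell_j$ decay exponentially, and $\ell_i'=4-\frac{\sqrt\pi}4\ell_i^{3/2}+o(1)$. Thus $N\to aI$.

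Near $aI$ we have $\Phi(N):(N-aI)\le-c|N-aI|^2$. A sufficiently small ball around $aI$ is therefore forward invariant for the perturbed equation when $\eta'$ is small. In that ball $|N-aI|$ decays exponentially, up to an error $O(\eta')$. By compactness, all exact orbits from $\mc K$ enter the concentric ball of half the radius within a fixed time. By Gronwall's inequality, the perturbed curves stay close to them during that time. The lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} B. Andrews, J. Clutterbuck, \emph{Time-interior gradient estimates for quasilinear parabolic equations}, Indiana Univ. Math. J. 58 (2009).
\bibitem{BBB} P. Biler, A. Boritchev, L. Brandolese, \emph{Large global solutions of the parabolic-parabolic Keller--Segel system in higher dimensions}, arXiv:2203.09130.
\bibitem{BCKSV} M. P. Brenner, P. Constantin, L. P. Kadanoff, A. Schenkel, S. C. Venkataramani, \emph{Diffusion, attraction and collapse}, Nonlinearity 12 (1999).
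\bibitem{Br} A. Bressan, \emph{Stable blow-up patterns}, J. Differential Equations 98 (1992).
\bibitem{CNNZ} T. T. Cao, V. T. Nguyen, N. Nouaili, H. Zaag, \emph{Nonradial blowup for the 3D Keller--Segel system}, arXiv:2612.48098.
\bibitem{CS} L. D. Chabi, P. Souplet, \emph{Sharp macroscopic blow-up behavior for the parabolic-elliptic Keller--Segel system in dimensions $n\ge3$}, arXiv:2601.14469.
\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, \emph{Collapsing-ring blowup solutions for the Keller--Segel system in three dimensions and higher}, arXiv:2112.15518.
\bibitem{CZ} C. Collot, K. Zhang, \emph{On the stability of type I self-similar blowups for the Keller--Segel system in three dimensions and higher}, arXiv:2406.11358.
\bibitem{FMZ} C. Fermanian Kammerer, F. Merle, H. Zaag, \emph{Stability of the blow-up profile of non-linear heat equations from the dynamical system point of view}, Math. Ann. 317 (2000).
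\bibitem{GMS} Y. Giga, N. Mizoguchi, T. Senba, \emph{Asymptotic behavior of type I blowup solutions to a parabolic-elliptic system of drift-diffusion type}, Arch. Ration. Mech. Anal. 201 (2011).
\bibitem{GS} I. Glogi\'c, B. Sch\"orkhuber, \emph{Stable singularity formation for the Keller--Segel system in three dimensions}, Arch. Ration. Mech. Anal. 248 (2024).
\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, \emph{A blow-up mechanism for a chemotaxis model}, Ann. Scuola Norm. Sup. Pisa 24 (1997).
\bibitem{HNW} T. Y. Hou, V. T. Nguyen, Y. Wang, \emph{$L^2$-based stability of blowup with log correction for semilinear heat equation}, arXiv:2404.09410.
\bibitem{KSV} K. Kang, A. Stevens, J. J. L. Vel\'azquez, \emph{Qualitative behavior of a Keller--Segel model with non-diffusive memory}, Comm. Partial Differential Equations 35 (2010).
\bibitem{KS} E. F. Keller, L. A. Segel, \emph{Initiation of slime mold aggregation viewed as an instability}, J. Theoret. Biol. 26 (1970).
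\bibitem{LSZ} T. Li, Y. Sun, K. Zhang, \emph{Nonradial stability of an infinite family of self-similar blow-up profiles for the three-dimensional Keller--Segel equation}, arXiv:2609.06479.
\bibitem{LZ} Z. Li, T. Zhou, \emph{Nonradial stability of self-similar blowup to Keller--Segel equation in three dimensions}, arXiv:2501.07073.
\bibitem{Lie} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.
\bibitem{LinZ} K. Lin, W. Zhang, \emph{Finite-time blow-up criterion for the fully parabolic Keller--Segel system in higher dimension}, arXiv:2612.01090.
\bibitem{MM} H. Matano, F. Merle, \emph{Classification of type I and type II behaviors for a supercritical nonlinear heat equation}, J. Funct. Anal. 256 (2009).
\bibitem{MZ} F. Merle, H. Zaag, \emph{Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$}, Duke Math. J. 86 (1997).
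\bibitem{OS} H. G. Othmer, A. Stevens, \emph{Aggregation, blowup, and collapse: the ABC's of taxis in reinforced random walks}, SIAM J. Appl. Math. 57 (1997).
\bibitem{RZ} M. Rascle, C. Ziti, \emph{Finite time blow-up in some models of chemotaxis}, J. Math. Biol. 33 (1995).
\bibitem{Sch} R. Schweyer, \emph{Stable blow-up dynamic for the parabolic-parabolic Patlak--Keller--Segel model}, arXiv:1403.4975.
\bibitem{SW} P. Souplet, M. Winkler, \emph{Blow-up profiles for the parabolic-elliptic Keller--Segel system in dimensions $n\ge3$}, Comm. Math. Phys. 367 (2019).
\bibitem{W13} M. Winkler, \emph{Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system}, J. Math. Pures Appl. 100 (2013).
\bibitem{W20a} M. Winkler, \emph{Single-point blow-up in the Cauchy problem for the higher-dimensional Keller--Segel system}, Nonlinearity 33 (2020).
\bibitem{W20b} M. Winkler, \emph{Blow-up profiles and life beyond blow-up in the fully parabolic Keller--Segel system}, J. Anal. Math. 141 (2020).
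\bibitem{Wo} G. Wolansky, \emph{A critical parabolic estimate and application to nonlocal equations arising in chemotaxis}, Appl. Anal. 66 (1997).
\end{thebibliography}

\end{document}
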